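\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\par\vspace{2ex}}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\disc}{disc}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\II}{\mathcal I}
\newcommand{\BB}{\mathcal B}
\newcommand{\N}{\mathrm N}
\newcommand{\one}{\mathbf 1}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
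\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{The second moment of the size of the $2$-Selmer group\\ of elliptic curves over global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a number field, or a global function field of characteristic at least $5$. We prove that the second moment of the size of the $2$-Selmer group of elliptic curves over $F$, ordered by height, equals $15$, with a power-saving error term. The second moment is also $15$ in every large family of elliptic curves over $F$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statements of main results}

Let $F$ be a global field of characteristic not $2$ or $3$. An elliptic curve over $F$ has a model
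\[
E_b\colon w^2=\chi_b(x):=x^3+Ax+B,\qquad b=(A,B)\in F^2,\qquad \Delta(b):=4A^3+27B^2\neq0,
\]
which is unique up to $(A,B)\mapsto(\lambda^4A,\lambda^6B)$. Its height is $H(E_b)=\prod_vH_v(b)$. Here $H_v(b)=\max\{|4A^3|_v,|27B^2|_v\}$ if $v$ is archimedean, and otherwise $H_v(b)$ is the least value of $|\lambda|_v^{12}$ for which $\lambda^{-4}A$ and $\lambda^{-6}B$ are integral at $v$. Over $\Q$ this is the usual naive height; the constants $4$ and $27$ play no role below.

Bhargava, Shankar, and Swaminathan~\cite{BSS} proved that the second moment of $|\Sel_2(E)|$ over $\Q$ is at most $15$, and observed that equality would follow from a tail estimate (see also~\cite[Theorem~2.1]{BSS2}). We determine the second moment over every $F$, with a power saving.

\begin{theorem}\label{main}
Let $F$ be a global field of characteristic not $2$ or $3$. There exists $\delta>0$ such that
\[
\sum_{H(E)\le X}|\Sel_2(E)|^2=\bigl(15+O_F(X^{-\delta})\bigr)\sum_{H(E)\le X}1,
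\]
where $E$ runs over the isomorphism classes of elliptic curves over $F$. The average of $|\Sel_2(E)|$ over the same curves is $3+O_F(X^{-\delta})$.
\end{theorem}

Local conditions may also be imposed. Suppose that for each place $v$ we are given a set of isomorphism classes of elliptic curves over $F_v$, whose models $b\in F_v^2$ form a set of positive measure with boundary of measure zero. The family of curves over $F$ satisfying these conditions is called \emph{large} if, for almost all $v$, every curve having an integral model with $v(\Delta)\le1$ is allowed. For example, the semistable curves form a large family.

\begin{theorem}\label{large}
In every large family of elliptic curves over $F$, ordered by height, the first and second moments of $|\Sel_2(E)|$ are $3$ and $15$.
\end{theorem}

It follows that the average of $|\Sel_2(E)|$ over pairs $(E,s)$ with $0\neq s\in\Sel_2(E)$ is $(15-3)/(3-1)=6$; compare~\cite[Theorem~1.2]{BSS}. It also follows that at least $10/21$ of the curves in a large family have nontrivial $2$-Selmer group. Indeed, $(|\Sel_2|-4)(|\Sel_2|-8)$ is nonnegative, has average $11$, and equals $21$ when $\Sel_2$ is trivial.

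Poonen and Rains~\cite{PR} conjecture that, over any global field, the $m^{\rm th}$ moment of $|\Sel_p(E)|$ is $\prod_{i=1}^m(p^i+1)$. For $p=2$, the first moment is due to Bhargava and Shankar~\cite{BS} over $\Q$, and to Bhargava, Shankar, and Wang~\cite{BSW} over global fields of characteristic not $2$ or $3$. Over $\Q$, Shankar and Taniguchi~\cite{ST} found a secondary term in the first moment. Over $\mathbb F_q(t)$, Landesman~\cite{La} and Feng, Landesman, and Rains~\cite{FLR} treat the limit in which $q$ tends to infinity before the height does. In our theorems the field is fixed, and $q$ need not be large.

We prove nothing about moments beyond the second. Our exponent $\delta$ is small, and we do not reach the value $1/12$ suggested by~\cite{ST}.

\subsection{Notation and background}\label{notation}

If $F$ is a number field, let $\infty$ be its set of archimedean places and let $d=[F:\Q]$. Otherwise let $\infty$ consist of one fixed place and let $d=1$. The remaining places are called primes. We write $\OO$ for the ring of elements integral at every prime, $\N$ for the ideal norm, $q_v=\N v$, and $\varpi$ for a uniformizer. Let $F_\infty=\prod_{v\in\infty}F_v$, and let $\A$ be the ring of adeles. For a vector $x$ over $F_\infty$, let $|x|$ be the largest ordinary absolute value of a coordinate at a place in $\infty$, and put $\|x\|=|x|^d$. Lipschitz constants refer to $|\cdot|$, and lengths to $\|\cdot\|$.

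We use Minkowski's theory over $F$ in the following form (see~\cite{BV,Th}). The successive minima $r_1\le\dots\le r_n$ of a normed $\OO$-lattice of rank $n$, defined using linear independence over $F$, have product comparable to the covolume. Vectors attaining them span a sublattice of bounded index, and there are $\asymp\prod_i\max(1,r/r_i)$ lattice vectors of length at most $r$.

Let $\TT\subset F_\infty^\times$ be the group of positive reals if $F$ is a number field, and the group of even powers of a uniformizer otherwise. From now on $t\in\TT$ and $X=\|t\|\ge1$, and we consider curves of height $O(X^6)$. The element $t$ acts on adelic points only at $\infty$, and $t^{-1}b$ means $(t^{-2}A,t^{-3}B)$. The positive constants $C$ and $\delta$ may change from line to line. They and all implied constants may depend on $F$, and $\eps>0$ is arbitrarily small.

\subsection{Summary of the proof}

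In~\cite{BSS}, a pair of Selmer elements is encoded by an integer $a$ and a symmetric $4\times4$ matrix that is \emph{special at $a$}, meaning that its $i\times i$ minors are divisible by $a^{i-1}$. Our starting point is that these divisibilities express the integrality of the Pl\"ucker coordinates of a Lagrangian subspace of $2\otimes2\otimes2$. Thus the space used in~\cite{BSS} is one chart on the cone $Y$ over the Lagrangian Grassmannian $\mathrm{LG}(4,8)$. In \S\ref{param} we show that the orbits of $\PGL_2^3$ on $Y$ parametrize triples of $2$-coverings with sum zero.

In \S\ref{local} and \S\ref{count} we count these orbits adelically, in the spirit of~\cite{BS,Po}. Rational points on flag varieties were counted by Franke, Manin, and Tschinkel~\cite{FMT}. We need polynomial dependence on the local conditions, and obtain it by Poisson summation in the chart, as in~\cite{BSS}.

The tail estimate is proved in \S\ref{tail}. Suppose that $\fp^2\mid\Delta$ for a large prime $\fp$. If $\fp\mid A$, we run a version of Ekedahl's geometric sieve~\cite{Ek,BHB} along the lines of $\mathrm{LG}(4,8)$. If $\fp\nmid A$, the Lagrangian has unusually small covolume in a neighboring symplectic lattice, and counting in such lattices handles $\N\fp\le X^{1.01}$. For larger $\fp$, the cubic field defined by $\chi_b$ has a much smaller generator, and we apply our upper bound for the second moment at a smaller height. In \S\ref{final} we sieve, expanding the local weights into periodic functions as in~\cite{ST}.

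\section{Parametrization of pairs of $2$-Selmer elements}\label{param}

In this section $k$ is a field in which $6$ is invertible. We recall the theory of binary quartic forms, and then describe the orbits on the Lagrangian cone.

\subsection{Binary quartic forms}

Let $V$ be the plane with basis $e_1=z$, $e_2=x$. The group $\PGL_2$ acts on the space $\Sym^4V\otimes\det^{-2}$ of binary quartic forms. Put $\iota(f)=(-I(f)/3,-J(f)/27)$, where $I,J$ are the classical invariants. The form $f_b=z(x^3+Axz^2+Bz^3)$ has $\iota(f_b)=b$ and discriminant $-\Delta(b)$.

Let $b\in k^2$ with $\Delta(b)\ne0$. The following facts are classical; see~\cite[Theorem~3.2]{BS} and~\cite[\S4.1]{BH}. The forms with invariants $b$ make up one orbit over $\bar k$, and the stabilizer of $f_b$ is the group scheme $E_b[2]$. Such a form $f$ over $k$ therefore has a class in $H^1(k,E_b[2])$, which determines its orbit. The class vanishes if and only if $f$ has a root in $\PP^1(k)$. It lies in the image of $E_b(k)/2E_b(k)$ if and only if $w^2=f(x,z)$ has a $k$-point, in which case $f$ is called \emph{soluble}. The class of $(x_0,w_0)\in E_b(k)$ is represented by
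\begin{equation}\label{quartic}
\tfrac14\bigl(x^4-6x_0x^2z^2+8w_0xz^3-(3x_0^2+4A)z^4\bigr).
\end{equation}
Over $F$, every Selmer class is represented by a quartic, by the Hasse principle for conics.

\subsection{The action of $\PGL_2^3$ on the Lagrangian cone}

Let $W=V\otimes V\otimes V$, with basis $e_{ijk}$ and symplectic form $\det^{\otimes3}$. Let $Y\subset\wedge^4W$ be the variety of nonzero decomposable vectors $y$ whose $4$-plane $\Lambda_y$ is Lagrangian. It has dimension $11$ and is homogeneous under $\Sp(W)$. Twisting the action of $\GL_2^3$ on $\wedge^4W$ by $(\det g_1\det g_2\det g_3)^{-2}$ gives an action of $G=\PGL_2^3$ on $Y$.

Using the first factor, regard an element of $W$ as a row of four linear forms in $x,z$, indexed by $11,12,21,22$. Define $f_1(u_1\wedge\dots\wedge u_4)$ to be the determinant with rows $u_1,\dots,u_4$. Permuting the factors cyclically gives $f_2$ and $f_3$. Each $f_i$ is a linear map to binary quartics, equivariant for the $i^{\rm th}$ factor of $G$ and invariant under the other two. The form $f_1(y)$ has a root in $\PP^1(k)$ if and only if $\Lambda_y$ contains a nonzero tensor $l\otimes N$ with $l\in V$ and $N\in V\otimes V$. The same holds for $f_2$ and $f_3$ with the factors permuted.

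The points at which the $x^4$-coefficient $a$ of $f_1$ is nonzero form a chart
\begin{equation}\label{chart}
y(a,S)=a\bigwedge_{j,k}\bigl(e_2\otimes e_{jk}-e_1\otimes Se_{jk}\bigr),\qquad f_1(y(a,S))=a\det(x-zS),
\end{equation}
where $S$ is self-adjoint for the symmetric form $\det^{\otimes2}$ on $V\otimes V$. We identify such operators with symmetric matrices. The coordinates of $y(a,S)$ are $\pm a$ times the minors of $S$, of all sizes.

Now put
\begin{equation}\label{section}
\begin{gathered}
\lambda_1=e_{112}-e_{121},\qquad \lambda_2=e_{211}-e_{112},\qquad \lambda_3=e_{122}+e_{212}+e_{221}+Ae_{111},\\
\lambda_4=e_{222}-Ae_{112}-2Be_{111},\qquad \kappa(b)=-\tfrac12\lambda_1\wedge\lambda_2\wedge\lambda_3\wedge\lambda_4.
\end{gathered}
\end{equation}
The $\lambda_i$ are independent and pairwise orthogonal, so $\kappa(b)\in Y$. Since $\kappa(b)$ is fixed by cyclic permutations of the factors, for each $i$ we have
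\[
f_i(\kappa(b))=-\frac12\det\begin{pmatrix}0&z&-z&0\\x&-z&0&0\\Az&x&x&z\\-2Bz&-Az&0&x\end{pmatrix}=f_b.
\]
If $g_c\in G$ multiplies $e_1$ by $c$ in each factor, then
\begin{equation}\label{homog}
\kappa(c^2A,c^3B)=c\,g_c\kappa(A,B).
\end{equation}

\begin{proposition}\label{orbits}
The quartics $f_1(y),f_2(y),f_3(y)$ have the same invariants, which we denote by $\iota(y)$. If $b\in k^2$ and $\Delta(b)\ne0$, then taking the classes of these quartics identifies the $G(k)$-orbits on the fiber $Y_b(k)$ with the triples $(s_1,s_2,s_3)$ in $H^1(k,E_b[2])$ such that $s_1+s_2+s_3=0$ and each $s_i$ is represented by a quartic. The stabilizers are isomorphic to $E_b[2]^2$.
\end{proposition}

\begin{proof}
Work first over $\bar k$, and fix a quartic $f$ with invariants $b$ and nonzero leading coefficient. By~\eqref{chart}, the fiber $f_1^{-1}(f)$ consists of the self-adjoint operators with a given separable characteristic polynomial. The last two factors of $G$ act on it as $\SO_4/\{\pm1\}$, by conjugation. Each operator has an orthonormal eigenbasis, so this action is transitive with stabilizers of order $4$. Hence $G$ is transitive on the fiber of $\iota\circ f_1$ over $b$, with stabilizers of order $16$. That fiber contains $\kappa(b)$, which proves the first assertion on a dense set and therefore everywhere.

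The stabilizer $\Gamma_b$ of $\kappa(b)$ is a subgroup of the \'etale group $E_b[2]^3$, stable under cyclic permutations. For the generic $b$, the Galois module $E_b[2]$ is absolutely irreducible, so $\Gamma_b=E_b[2]\otimes D$ for a cyclically stable plane $D\subset\mathbb F_2^3$. The only such plane consists of the vectors with sum zero. By specialization and comparison of orders, $\Gamma_b$ is the kernel of summation whenever $\Delta(b)\neq0$. The proposition follows, since the $G(k)$-orbits correspond to the kernel of $H^1(k,\Gamma_b)\to H^1(k,G)$.
\end{proof}

We treat the first two moments together. For $m=2$ the triple $(G,Y,\kappa)$ is as above. For $m=1$ we take $G=\PGL_2$, $Y$ the nonzero quartics, $\kappa(b)=f_b$, and $f_1$ the identity. A point $y$ is \emph{soluble} if its quartics are. A point $y\in Y_b(F)$ is \emph{generic} if neither $\chi_b$ nor any of its quartics has a root over $F$; it then has $\Delta\neq0$ and trivial stabilizer in $G(F)$. When $\chi_b$ is irreducible, the number of generic, everywhere locally soluble orbits on $Y_b(F)$ is $n_m(b)$, where
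\[
n_1(b)=|\Sel_2(E_b)|-1,\qquad n_2(b)=(|\Sel_2(E_b)|-1)(|\Sel_2(E_b)|-2).
\]

For $m=2$, the stabilizer in $\Sp(W)$ of a point of $Y$ has no nontrivial characters, so $Y$ carries an invariant volume form $\omega$. In the chart it is $a^4\,da\,dS$. For $m=1$, let $\omega$ be the standard form. In both cases $\omega$ is homogeneous of degree $5$. Let $\omega_G$ be an invariant volume form on $G$.

\begin{lemma}\label{jacobian}
The map $(g,b)\mapsto g\kappa(b)$ pulls $\omega$ back to $c\,\omega_G\,dA\,dB$ for a constant $c\neq0$. In particular, it is \'etale.
\end{lemma}

\begin{proof}
By invariance, the pullback has this shape with $c$ a polynomial in $A$ and $B$. Both $\omega$ and $dA\,dB$ have degree $5$, so~\eqref{homog} shows that $c$ is constant. It is nonzero because $\iota(g\kappa(b))=b$ and the stabilizers are finite \'etale where $\Delta\ne0$.
\end{proof}

\section{Preliminary results about local weights}\label{local}

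In this section we construct functions on $Y(\A)$ that count each soluble orbit once. Give $G(\A)$, $Y(\A)$, and $\A\times\A$ their Tamagawa measures, factored so that $G(\OO_v)$ and $\OO_v^2$ have volume $1$ at every prime. Let $Y(\OO_v)$ be the set of points with integral coordinates, not necessarily primitive, and let $\one_v$ be its characteristic function. Locally or adelically, write $\Orb(\phi,y)=\int_G\phi(g^{-1}y)\,dg$. Lemma~\ref{jacobian} and the product formula give, for $\phi=\prod_v\phi_v$,
\begin{equation}\label{mass}
\int_{Y(\A)}\phi=\prod_v\int_{F_v^2}\mu(\phi_v,b)\,db,\qquad
\mu(\phi_v,b):=\frac1{|E_b[2](F_v)|^m}\sum_{y\in G(F_v)\backslash Y_b(F_v)}\Orb(\phi_v,y).
\end{equation}
Here and below, $F_\infty$ is treated as a single factor.

For fixed $A\neq0$, the $B$ with $|\Delta|_v\le\rho$ have measure $\ll\min(\rho^{1/2},\rho|A|_v^{-3/2})\le\rho^{3/4}|A|_v^{-3/4}$. Hence, uniformly in $v$,
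\begin{equation}\label{density}
\Vol\{b\in\OO_v^2:|\Delta(b)|_v\le\rho\}\ll\rho^{3/4},
\end{equation}
and likewise on bounded sets at the places in $\infty$.

\subsection{Integral orbits}

For integral $b$, define ideals $\fs=\fs(b)$ and $\ft=\ft(b)$ by
\[
v(\fs)=\lfloor v(\Delta)/2\rfloor,\qquad v(\ft)=\min\{\lfloor v(A)/2\rfloor,\lfloor v(B)/3\rfloor\}.
\]

\begin{lemma}\label{integral}
Let $v\nmid6$ be a prime, let $b\in\OO_v^2$ with $\Delta\ne0$, and let $y\in Y_b(F_v)$.
\begin{itemize}
\item[\rm(a)] We have $\Orb(\one_v,y)\ll(1+v(\Delta))^3q_v^{3v(\ft)}$.
\item[\rm(b)] If $v(\Delta)\le1$, then $y$ is soluble if and only if its classes are unramified. In that case $\Orb(\one_v,y)=1$, and otherwise $\Orb(\one_v,y)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
The orbital integral counts the points of $G(F_v)/G(\OO_v)$ at which $y$ is integral. For (a), it therefore suffices to show that a quartic $f$ with invariants $b$ is integral at $O((1+v(\Delta))q_v^{v(\ft)})$ vertices of the tree of $\PGL_2(F_v)$.

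Root the tree at a vertex where the valuation $n$ of the content of $f$ is largest. We may assume that $0\le n\le v(\ft)$. Write $f=\varpi^n\ell_1\ell_2\ell_3\ell_4$ with primitive linear forms over $\bar F_v$. The vertices at distance $k$ correspond to $\xi\in\PP^1(\OO_v/\varpi^k)$, and the content there has valuation
\[
n-2k+\sum_j\min\{k,v(\ell_j(\xi))\}.
\]
Maximality of $n$ gives $\sum_j\min\{1,v(\ell_j(\xi))\}\le2$, so the displayed sum is at most $2\max_j\max\{1,v(\ell_j(\xi))\}$. If $f$ is integral at this vertex and $k>n/2$, it follows that $\xi$ is determined modulo $\varpi^{\lceil k-n/2\rceil}$ up to four choices. So there are $O(q_v^{n/2})$ such vertices for each $k$. Moreover, integrality forces $\varpi^{2k}\mid f(\xi)$ and $\varpi^k\mid f'(\xi)$, whence $2k\le v(\Delta)$. This proves (a).

Suppose that $v(\Delta)\le1$. The component group of $E_b$ is trivial, so $E_b(F_v^{\rm ur})$ is $2$-divisible and soluble classes are unramified. The groups of soluble and of unramified classes both have order $|E_b[2](F_v)|$, so they coincide. An integral quartic with invariants $b$ has a simple root over the algebraic closure of the residue field. Lifting this root, moving it to infinity, scaling, and completing the cube carries the quartic to $f_b$ over $\OO_v^{\rm ur}$. Thus integral points have unramified classes.

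Conversely, if the classes are unramified, then $y\in G(F_v^{\rm ur})\kappa(b)$, so $y$ is integral at some point of $G(F_v^{\rm ur})/G(\OO_v^{\rm ur})$. The inequality $2k\le v(\Delta)$ shows that this point is unique. It is therefore Galois invariant, and defined over $F_v$ by Lang's theorem.
\end{proof}

\subsection{Functions of bounded complexity}

A \emph{weight of complexity at most $R$} is a function $\Phi=\Phi_\infty\prod_v\Phi_v$ on $\A\times\A$, whose factors take values in $[0,1]$, of the following kind. The factor $\Phi_\infty$ is supported in a fixed ball and has Lipschitz constant at most $R$. For some ideal $\fm$ of norm at most $R$, the factor $\Phi_v$ is supported on $\OO_v^2$ and defined modulo $\fm$ if $v\mid\fm$, and is the characteristic function of $\OO_v^2$ otherwise.

A function $\phi_v\colon Y(F_v)\to[-1,1]$ has \emph{level $\fm$} if it is supported on $\fm^{-1}Y(\OO_v)$ and depends only on the coordinates modulo $\fm$. A function $\phi_\infty$ on $Y(F_\infty)$ is \emph{$R$-tame} if its absolute value and its Lipschitz constant are at most $R$, and $R^{-1}\le|y_v|\le R$ on its support for each $v\in\infty$. We say that $\phi=\phi_\infty\prod_v\phi_v$ has \emph{complexity at most $R$} if $\phi_\infty$ is $R$-tame and, for some $\fm$ of norm at most $R$, the factor $\phi_v$ has level $\fm$ when $v\mid\fm$ and equals $\one_v$ otherwise. We always take $R\ge2$.

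\begin{lemma}\label{test}
Let $v$ be $\infty$ or a prime with $q_v\le R$. Let $\Phi_v$ be a factor of a weight of complexity at most $R$, and suppose that $\Delta$ has absolute value at least $1/R$ on its support $($at each place, if $v=\infty)$. Then there is a function $\phi_v\ge0$ such that $\Orb(\phi_v,y)$ is $\Phi_v(\iota(y))$ for soluble $y$ and $0$ for other $y$. It is $R^C$-tame if $v=\infty$, and otherwise has a level of norm at most $R^C$, with $C$ independent of $v$.
\end{lemma}

\begin{proof}
We make three observations about points with $|\Delta|\gg1/R$.

First, if $y$ and $gy$ have coordinates at most $R^{O(1)}$, then so does $g$, even over $\bar F_v$. It suffices to check this for quartics. The transporter scheme is finite over the affine variety of pairs $(f,f')$ with equal invariants and $\Delta\ne0$. So the coordinates of $g$ satisfy fixed monic equations over $F[f,f',1/\Delta]$, and these give a bound that is uniform in $v$.

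Second, a soluble orbit with bounded invariants has a representative with coordinates at most $\rho=R^{O(1)}$. Indeed, if $x_0$ is large, then after $x$ is scaled by $w_0/x_0$ the form~\eqref{quartic} is proportional to one close to $(x-z)^3(x+3z)$, and so has a root. For a prime $v\nmid6$ it is enough that $x_0\notin\OO_v$. Thus every soluble quartic is equivalent to $f_b$ or to a form~\eqref{quartic} with bounded coefficients, and we may assume that all the $f_i(y)$ are bounded. Now write $y=g\kappa(b)$ over $\bar F_v$ and apply the first observation to the quartics.

Third, among points with coordinates at most $R^{O(1)}$, solubility is constant on balls of radius $R^{-O(1)}$. At a real place, solubility can change only across $\Delta=0$, and at a complex place there is nothing to prove. At a nonarchimedean place, scale $f$ by a square to make it integral, and suppose that $f(\xi)$ is a square for a primitive $\xi$. If $|f(\xi)|_v<|\Delta(f)|_v^2$, then Hensel's lemma gives a root of every nearby form $f'$. Otherwise $f'(\xi)/f(\xi)$ is a square for every nearby $f'$.

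Let $\beta$ be the characteristic function of the ball of radius $\rho$. In the archimedean case, take instead a Lipschitz cutoff equal to $1$ on the ball of radius $2\rho$ and vanishing outside that of radius $3\rho$. For soluble $y$ in the support of $\Phi_v\circ\iota$, put
\[
\phi_v(y)=\Phi_v(\iota(y))\,\beta(y)/\Orb(\beta,y),
\]
and put $\phi_v(y)=0$ otherwise. This has the required orbital integrals. By the second observation, the denominator is at least $1$ at a prime and is $\gg1$ at $\infty$. By the first, on the support of $\beta$ it is an integral over $g$ of size at most $R^{O(1)}$. It is therefore constant on balls of radius $R^{-O(1)}$, or has Lipschitz constant $R^{O(1)}$. The third observation finishes the proof.
\end{proof}

Since $|E(F_v)/2E(F_v)|=|2|_v^{-1}|E[2](F_v)|$, any function with these orbital integrals satisfies
\begin{equation}\label{localmass}
\mu(\phi_v,b)=|2|_v^{-m}\Phi_v(b).
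\end{equation}

\section{Counting orbits via equidistribution}\label{count}

Let $\tau_1=2$ and $\tau_2=8$ be the Tamagawa numbers of $G$ for $m=1,2$; see~\cite{We}. This section is devoted to the following result.

\begin{theorem}\label{orbitcount}
If $\phi$ has complexity at most $R$, then
\[
\sum_{y\in G(F)\backslash Y(F),\ y\ \mathrm{generic}}\Orb(\phi,y/t)=\tau_mX^5\int_{Y(\A)}\phi+O(R^CX^{5-\delta}).
\]
\end{theorem}

Estimates with this error term follow from crude upper bounds when $R>X$, so in proving them we may assume that $R\le X$.

\subsection{Bounding the number of Lagrangian sublattices}

Let $M\subset W(F)$ be a self-dual $\OO$-lattice, and measure lengths by $\|g^{-1}u\|$ for some $g\in\Sp(W)(F_\infty)$. For a subspace $U$, let $H(U)$ be the covolume of $U\cap M$. A complete flag $0=U_0\subset\dots\subset U_4$ with $U_4$ Lagrangian has \emph{type} $(r_1,\dots,r_4)$ if $H(U_i)/H(U_{i-1})\asymp r_i$ for each $i$.

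\begin{lemma}\label{flags}
Given $U_{i-1}$, the number of $U_i$ that occur with it in a flag of type $(r_1,\dots,r_4)$ is
\[
\ll\prod_{j\ge i}\max(1,r_i/r_j)\max(1,r_ir_j),
\]
uniformly in $M$ and $g$. In particular, the number of Lagrangians with successive minima comparable to $r_1\le\dots\le r_4$ is $O(\prod_{i\le j}\max(1,r_ir_j))$. The number of these with a given shortest vector is $O(\prod_{2\le i\le j}\max(1,r_ir_j))$.
\end{lemma}

\begin{proof}
Fix one such flag through $U_{i-1}$. Its members and their orthogonal complements filter the lattice in $U_{i-1}^\perp/U_{i-1}$. By self-duality, the graded pieces have covolumes comparable to $r_j$ and $1/r_j$ for $j\ge i$. Every possible $U_i$ is spanned over $U_{i-1}$ by a vector of length $O(r_i)$ in this lattice. Count such vectors one graded piece at a time.
\end{proof}

Take $M=W(\OO)$ and $g=1$, so that $r_1\ge1$. There are $O(r_1^8)$ choices for the shortest vector, and so $O(r_1^4(r_1r_2r_3r_4)^4)$ Lagrangians with given dyadic minima. Each Lagrangian $\Lambda$ carries $O(X/H(\Lambda))$ points $y\in Y(\OO)$ with $\|y\|\le X$. Hence there are $O(X^{5+\eps})$ such points in all. For small $\sigma>0$, all but $O(X^{5-4\sigma+\eps})$ of them satisfy
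\begin{equation}\label{balanced}
X^{1/4-\sigma}\le r_1(\Lambda_y)\le r_4(\Lambda_y)\ll X^{1/4+3\sigma}.
\end{equation}
We call these points and their Lagrangians \emph{balanced}. A balanced Lagrangian carries $O(X^{4\sigma})$ points.

\subsection{Fourier analysis in the chart}

\begin{proposition}\label{points}
If $\phi$ has complexity at most $R$, then $\sum_{y\in Y(F)}\phi(y/t)=X^5\int\phi+O(R^CX^{5-\delta})$.
\end{proposition}

\begin{proof}
For $m=1$ this is a Riemann sum over residue classes, so let $m=2$. Since $\Sp(W)(\OO)$ is Zariski dense, finitely many of its translates of the chart cover the compact space $\mathrm{LG}(4,8)(F_\infty)$. By a partition of unity, we may assume that $\phi_\infty$ is supported on points $y(a,S)$ with $|S|\ll1$ and $R^{-1}\ll|a_v|\ll R$ for $v\in\infty$. Approximating $\phi_\infty$ to within a small negative power of $X$, and increasing $R$ accordingly, we may also assume that it is smooth with $k^{\rm th}$ derivatives $O_k(R^{k+1})$. In the function field case we assume instead that it is constant on balls of radius $1/R$. Fix a nontrivial character $\psi$ of $\A/F$. Enlarge $\fm$ by a fixed factor so that, for $v\nmid\fm$, the element $2$ is a unit and $\psi_v$ has conductor $\OO_v$. Poisson summation in $S$ turns our sum into
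\begin{equation}\label{poisson}
\sum_{a\in F^\times}\ \sum_{\Xi=\Xi^T}\widehat\phi_\infty(a/t,\Xi)\prod_v\widehat\phi_v(a,\Xi),\qquad
\widehat\phi_v(a,\Xi)=\int\phi_v(y(a,S))\psi_v(\operatorname{tr}\Xi S)\,dS.
\end{equation}

\medskip\noindent{\sf Step 1: Local bounds.} Fix a prime $v$, and put $q=q_v$ and $k=v(a)$. Let $\mathcal S_k$ be the set of $S$ modulo $\OO_v$ for which $y(a,S)$ is integral. These are the $S$ whose elementary divisors have denominators $\varpi^{k_i}$ with $k_1\ge\dots\ge k_4\ge0$ and $\sum k_i\le k$. Such an $S$ is determined by a sublattice of $\OO_v^4$ of cotype $(k_i)$ and a symmetric pairing on the quotient. These can be chosen in $O(q^{\sum(5-2i)k_i})$ and $q^{\sum ik_i}$ ways. Summing over $(k_i)$, and counting matrices of rank at most one when $k=1$, we get
\begin{equation}\label{Sk}
|\mathcal S_0|=1,\qquad|\mathcal S_1|=q^4,\qquad|\mathcal S_k|\ll q^{4k}.
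\end{equation}

Suppose that $v\nmid\fm$. Then $\widehat\phi_v$ vanishes unless $\Xi$ is integral, in which case it equals $\sum_{S\in\mathcal S_k}\psi_v(\operatorname{tr}\Xi S)$. Let $\Xi\ne0$ have content $\varpi^e$, let $S$ have denominator $\varpi^j$, and suppose that $n=j-e\ge1$. The function $\gamma\mapsto\operatorname{tr}(\Xi\gamma S\gamma^T)$ is $\varpi^{-n}$ times a primitive quadratic form in the entries of $\gamma$. By the evaluation of Gauss sums, the average of $\psi_v$ of this function over $\mathrm{Mat}_4(\OO_v)$ has absolute value at most $q^{-n/2}$. Over a residue class modulo $\varpi$ the bound is $q^{1-n/2}$. The average over $\GL_4(\OO_v)$ is thus $\ll\min(q^{-1/2},q^{1-n/2})\le q^{-n/8}$. Now $\mathcal S_k$ is stable under $\GL_4(\OO_v)$, and at most $q^{2k}$ of its elements have $j\le k/5$. Therefore
\begin{equation}\label{fourier}
\widehat\phi_v(a,\Xi)\ll q^{4k-k/40+e/8}.
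\end{equation}

\medskip\noindent{\sf Step 2: The terms with $\Xi\neq0$.} The finite part of $\phi$ is invariant under translation of $S$ by $\fm^2$. So in~\eqref{poisson} the entries of $\Xi$ lie in a fixed multiple of $\fm^{-2}$, while $a\in\fm^{-1}$ and $\|a\|\le R^CX$. Use~\eqref{Sk} at the primes dividing $\fm$, \eqref{fourier} at the other primes, and the rapid decay of $\widehat\phi_\infty$. The terms with $\Xi\ne0$ contribute
\[
\ll R^CX^{4+\eps}\sum_a\N(a')^{-1/40},
\]
where $a'$ is the part of the ideal $(a)$ prime to $\fm$. Each $a'$ arises from $O(X^\eps)$ elements $a$ in our range, so this is $O(R^CX^{5-1/40+\eps})$.

\medskip\noindent{\sf Step 3: The terms with $\Xi=0$.} Put $\Psi_v(a)=|a|_v^4\widehat\phi_v(a,0)$. By the product formula, these terms sum to
\[
X^4\sum_{a\neq0}\Psi_\infty(a/t)\prod_v\Psi_v(a).
\]
Replacing the sum by an integral over $\A$ gives $X^5\int\phi$, since $\omega=a^4\,da\,dS$. It remains to justify the replacement.

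For $v\nmid\fm$, the function $\Psi_v$ is bounded, depends only on $v(a)$, and equals $1$ when $v(a)\in\{0,1\}$. Write it as the characteristic function of $\OO_v$ plus terms supported on $v(a)=k$ for $k\ge2$. For $v\mid\fm$, it is $O(|\fm|_v^{-4})$ and invariant under multiplication by $1+\fm^2\OO_v$; split it according to $v(a)$. This expands $\prod_v\Psi_v$ into terms indexed by fractional ideals $\fd$ for which $\fd\fm^3$ is integral and squarefull. Each term is supported on $\fd$, is $O(R^C\N\fd^\eps)$, and is periodic modulo an ideal of norm at most $R^C\N\fd^2$. Let $\eta>0$ be small. For $\N\fd\le X^\eta$, the sum over $a$ is a Riemann sum for the integral, and the total error is $O(R^CX^{1-\delta})$. The remaining $\fd$ contribute $\ll R^CX\sum\N\fd^{-1+\eps}\ll R^CX^{1-\eta/3}$ to both the sum and the integral.
\end{proof}

\begin{lemma}\label{nongeneric}
The points that are not generic contribute $O(R^CX^{5-\delta})$ to $\sum_y|\phi(y/t)|$.
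\end{lemma}

\begin{proof}
Consider the points at which one chosen polynomial among $\chi_{\iota(y)}$ and the $f_i(y)$ has a rational root. For a large prime $v\nmid\fm$, they avoid the set $Z_v\subset Y(\OO_v)$ on which that polynomial is irreducible modulo $v$. The relative measure $p_v$ of $Z_v$ is $\gg1$. Indeed, a positive proportion of quartics modulo $v$ are irreducible, and a positive proportion have irreducible resolvent. For $m=2$, the fiber of $f_i$ over a separable quartic is homogeneous under $\PGL_2^2$ with finite stabilizers, so it has $\asymp q_v^6$ points by Lang's theorem.

Let $\mathcal P$ consist of the first $\lceil X^\eta\rceil$ such primes, and let $D(y)=\sum_{v\in\mathcal P}(\one_{Z_v}(y)-p_v)$. Expanding the square and applying Proposition~\ref{points} gives
\[
\sum_y|\phi(y/t)|D(y)^2\ll R^C\bigl(X^{5+\eta}+X^{5-\delta+C\eta}\bigr).
\]
Our points have $D(y)^2\gg X^{2\eta}$, and the lemma follows on taking $\eta$ small.
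\end{proof}

\subsection{Bounding the number of generic points in the cusp}

By reduction theory, there is a fundamental domain $\FF$ for $G(F)\backslash G(\A)$ whose elements have the form $g=\alpha g'$. Here $g'$ lies in a fixed compact set, and the $i^{\rm th}$ component of $\alpha$ is $\operatorname{diag}(\alpha_i,\alpha_i^{-1})$, with $\alpha_i\in\TT$ and $t_i:=\|\alpha_i\|\ge1$. Put $T(g)=\prod_it_i$. We may choose $\FF$ inside a Siegel set, so that the part on which $T(g)\asymp T$ has measure $O(T^{-2+\eps})$.

\begin{lemma}\label{cusp}
For $g\in\FF$, there are $O(R^CX^{5+\eps}T(g)^{5/3})$ generic $y$ with $\phi(g^{-1}y/t)\ne0$.
\end{lemma}

\begin{proof}
After clearing denominators and replacing $X$ by $R^CX$, we must count generic $y\in Y(\OO)$ with $\|\alpha^{-1}y\|\le X$. If $m=1$, the coefficient with the shortest range is nonzero, so the count is $O(X^5)$.

Let $m=2$, and suppose by symmetry that $t_1\ge t_2\ge t_3$. Measure lengths by $\|\alpha^{-1}u\|$. Since $\Lambda_y$ meets $e_1\otimes V\otimes V$ trivially, it projects injectively to the span of the $e_{2jk}$. These vectors have lengths
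\[
t_1/(t_2t_3),\qquad t_1t_3/t_2,\qquad t_1t_2/t_3,\qquad t_1t_2t_3.
\]
So the minima of $\Lambda_y$ satisfy $r_1\ge1/t_3$ and $r_2\ge1$, and $t_1^4\ll H(\Lambda_y)\ll X$. By Lemma~\ref{flags}, there are $O(t_3^5(r_1r_2r_3r_4)^5)$ Lagrangians with given dyadic minima. Each carries $O(X/H(\Lambda))$ points, and $t_3^5\le T(g)^{5/3}$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{orbitcount}:} Generic points have trivial stabilizers, so the sum unfolds to
\begin{equation}\label{unfold}
\int_\FF\ \sum_{y\ \mathrm{generic}}\phi(g^{-1}y/t)\,dg.
\end{equation}
By Lemma~\ref{cusp}, the region $T(g)>T$ contributes $O(R^CX^{5+\eps}T^{-1/4})$. When $T(g)\le T$, the function $y\mapsto\phi(g^{-1}y)$ has complexity at most $(RT)^C$. By Proposition~\ref{points} and Lemma~\ref{nongeneric}, the inner sum is then $X^5\int\phi+O((RT)^CX^{5-\delta})$. This region has measure $\tau_m+O(1/T)$. Take $T$ to be a small power of $X$.\hfill$\Box$

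\section{A tail estimate}\label{tail}

In this section $m=2$. Let $\II(X)$ be the set of $b\in\OO^2$ with $\|A\|\le X^2$, $\|B\|\le X^3$, and $\Delta\ne0$. Let $h(b)$ be the number of classes in $H^1(F,E_b[2])$ that are unramified at every prime. It depends only on the algebra $F[x]/(\chi_b)$. We prove the following.

\begin{theorem}\label{tailthm}
For every $\eta>0$ there exists $\delta>0$ such that
\[
\sum_{b\in\II(X),\ \N\fs(b)>X^\eta}\N\ft(b)^3\,h(b)^2\ll_\eta X^{5-\delta}.
\]
\end{theorem}

\subsection{Reduction to counting points}

The groups $H^1(F_v,E_b[2])$ have bounded order. So changing the local conditions at $\infty$ and at the divisors of an ideal of norm $X^{O(1)}$ changes $h(b)$ by a factor of at most $O(X^\eps)$. In particular, $|\Sel_2(E_b)|\ll X^\eps h(b)$ on $\II(X)$. If $\chi_b$ is reducible, then $E_b[2]$ is an extension of $\mathbb Z/2$ by $\mathbb Z/2$, so $h(b)\ll X^\eps$. Such a $b$ is determined by $A$ and a root, so there are only $O(X^3)$ of them in $\II(X)$. We discard them from now on.

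By Lemma~\ref{jacobian}, the set $\Omega_v=G(\OO_v)\kappa(\OO_v^2)$ is compact and open. By~\eqref{homog}, it is stable under scaling by units. Fix a finite set $\Sigma$ of primes, containing the divisors of $6$, outside which the elements of $\FF$ are integral and the map of Lemma~\ref{jacobian} is \'etale over $\OO_v$. For $v\notin\Sigma$, Hensel's lemma shows that membership in $\Omega_v$ is a condition modulo $v$.

\begin{lemma}\label{upper}
{\rm(a)} If $\Phi$ is a weight of complexity at most $R$, then
\[
\sum_{b,\ \Delta\neq0}\Phi(t^{-1}b)h(b)^2\ll X^{5+\eps}\int\Phi+R^CX^{5-\delta}.
\]
In particular,
\begin{equation}\label{total}
\sum_{b\in\II(X)}h(b)^2\ll X^{5+\eps}.
\end{equation}
{\rm(b)} For $\BB\subset\II(X)$ and $T\ge1$, we have $\sum_{b\in\BB}h(b)^2\ll X^\eps(|\BB|+X^5T^{-1/4}+|\mathcal Y|)$. Here $\mathcal Y$ is the set of generic $y\in c^{-1}Y(\OO)$ with $\|y\|\ll T^4X$ and $\iota(y)\in\BB$ that lie in $\Omega_v$ for every prime $v\notin\Sigma$ dividing $\Delta$, and $c\in\OO$ is a fixed nonzero element.
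\end{lemma}

\begin{proof}
We may assume that the primes of $\Sigma$ divide $\fm$. Fix a nonnegative Lipschitz function with compact support in the open set $G(F_\infty)\kappa(F_\infty^2)$, equal to $1$ near the image under $\kappa$ of the fixed ball supporting $\Phi_\infty$. Let $\phi_\infty$ be its product with $\Phi_\infty\circ\iota$. Put $\phi_v=\one_{\Omega_v}\cdot(\Phi_v\circ\iota)$ for $v\mid\fm$, and $\phi_v=\one_v$ otherwise. Then $\phi$ has complexity at most $R^C$, and $\int\phi\ll\int\Phi$ by Lemma~\ref{jacobian}.

Let $\mathcal H_b\subset\Sel_2(E_b)$ consist of the classes that are trivial at $\infty$ and at the divisors of $\fm\Delta$, and unramified elsewhere. Exactly $(|\mathcal H_b|-1)(|\mathcal H_b|-2)$ generic orbits have all their classes in $\mathcal H_b$, and
\[
h(b)^2\ll X^\eps\bigl(1+(|\mathcal H_b|-1)(|\mathcal H_b|-2)\bigr).
\]
Each of these orbits is locally that of $\kappa(b)$ at $\infty$ and at the divisors of $\fm\Delta$. By~\eqref{homog} and Lemma~\ref{integral}(b), it satisfies $\Orb(\phi,y/t)\gg\Phi(t^{-1}b)$. Part (a) follows from Theorem~\ref{orbitcount}, together with a lattice point count for the term $1$.

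For (b), take a fixed $\Phi$ with $\Phi(t^{-1}b)=1$ on $\II(X)$. The bound $\Orb(\phi,y/t)\gg1$ persists if we integrate only over those $g$ with $g_v^{-1}y\in\Omega_v$ for every prime $v\mid\Delta$. Sum these restricted integrals over the orbits above $\BB$, and unfold as in~\eqref{unfold}. Lemma~\ref{cusp} bounds the region $T(g)>T$, and only points of $\mathcal Y$ contribute to the rest.
\end{proof}

\subsection{Primes of multiplicative reduction}

\begin{proposition}\label{mult}
For every $\eta>0$ there exists $\delta>0$ with the following property. There are $O_\eta(X^{5-\delta})$ generic $y\in Y(\OO)$ with $\|y\|\le X$ such that $y\in\Omega_\fp$, $\fp^2\mid\Delta$, and $\fp\nmid A$ for some prime $\fp$ with $X^\eta<\N\fp\le X^{1.01}$.
\end{proposition}

We use a family of neighbors of $W(\OO)$, in the sense of Kneser. Let $M_0\subset W(F_\fp)$ be the $\OO_\fp$-span of $\varpi^{-1}e_{222}$, $\varpi e_{111}$, and the other six $e_{ijk}$. Given a triple $w$ of lines in $V(\OO/\fp)$, choose $\gamma\in\GL_2(\OO_\fp)^3$ carrying the line of $e_2$ to $w_i$ in the $i^{\rm th}$ factor. Let $M_w$ be the lattice that equals $\gamma M_0$ at $\fp$ and $W(\OO)$ elsewhere. It is self-dual and does not depend on the choice of $\gamma$.

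Call $u\in W(F)$ \emph{indecomposable} if it is not of the form $l\otimes N$ with respect to any of the three factors. Every nonzero vector in the Lagrangian of a generic point is indecomposable.

\begin{lemma}\label{short}
There is a constant $0<c_0<1$ such that, for large $P$ and $r\le c_0$, the number of triples $(\fp,w,u)$ with $P<\N\fp\le2P$, with $u\in M_w$ indecomposable, and with $\|u\|\le r$ is $O(P^{9/2+\eps}r^7)$.
\end{lemma}

\begin{proof}
Since $\|u\|<1$, the vector $u$ is not integral. Its polar part at $\fp$ is then a pure tensor that determines $w$, so it suffices to count pairs $(\fp,u)$.

Let $L\subset V(\OO)$ be the preimage of $w_1$, and let $l_1,l_2\in L$ attain its successive minima $\mu_1\le\mu_2$. Then $\mu_1\mu_2\asymp P$. We fix $\mu_1$ and $\mu_2$ up to a factor of $2$, at the cost of a factor $O(\log P)$. The element $D=\det(l_1,l_2)\in\fp$ has norm $O(P)$, so it is a uniformizer at $\fp$, and $l_1,l_2$ is a basis of $L$ at $\fp$. Since $u\in\fp^{-1}L\otimes V(\OO)\otimes V(\OO)$, Cramer's rule gives
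\[
Du=l_1\otimes N_1+l_2\otimes N_2,\qquad\|N_1\|\ll r\mu_2,\qquad\|N_2\|\ll r\mu_1,
\]
with integral $2\times2$ matrices $N_1$ and $N_2$. As $u$ is indecomposable, both are nonzero. The quadratic form $\mathcal Q(\xi_1,\xi_2)=\det(\xi_1N_1+\xi_2N_2)$ is nonzero too, because a pencil of singular $2\times2$ matrices has a common kernel or a common image.

Write an element of $\varpi M_0$ as $e_2\otimes N+\varpi e_1\otimes N'$. Modulo $\fp$, the matrix $N$ is a multiple of $e_{22}$ and $N'$ has no $e_{11}$-term, so $\det(\xi N+\xi'N')$ is a multiple of $\xi'^2$. In terms of $l_1$ and $l_2$, this says the following. The rows of the matrix $(l_1\ l_2)$ span a line $\rho$ modulo $\fp$, and the reduction of $\mathcal Q$ vanishes to order at least two at $\rho$.

Given $\fp$ and $\rho$, there are $O(1)$ choices for $(l_1\ l_2)$. Indeed, its rows are independent vectors of a fixed sublattice of $\OO^2$ of index $\N\fp$, and they lie in a box of volume $O(P)$. So it remains to count quadruples $(N_1,N_2,\fp,\rho)$.

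If $\mathcal Q\not\equiv0\pmod\fp$, then $\fp\mid\disc\mathcal Q$, and $\rho$ is determined by $\mathcal Q$ and $\fp$. Suppose instead that $\mathcal Q\equiv0\pmod\fp$. The coefficients of $\xi_1\xi_2$ and $\xi_2^2$ have norm $O(r^2P)$, so they vanish if $c_0$ is small. Then $\disc\mathcal Q=0$, and $\fp$ divides the remaining coefficient, which leaves $O(1)$ choices for $\fp$. Thus a pair $(N_1,N_2)$ gives $O(1)$ quadruples if $\disc\mathcal Q\ne0$, and $O(P)$ otherwise.

There are $O(r^8P^4)$ pairs in all. For fixed $N_2\ne0$, the discriminant is a nonzero polynomial in $N_1$, so it vanishes for $\ll(r\mu_1)^4(r\mu_2)^3\ll r^7P^{7/2}$ pairs. The lemma follows.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{mult}:} Let $y$ and $\fp$ be as in the statement, with $b=\iota(y)$ and $P<\N\fp\le2P$. The double root of $\chi_b$ modulo $\fp$ lifts to a root $x_0\in\OO_\fp$ of $\chi_b'$, and $\fp^2\mid\Delta$ gives $\fp^2\mid\chi_b(x_0)$. From~\eqref{section} and $A=-3x_0^2$ we find
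\[
\lambda_4-x_0\lambda_3\equiv u_0:=(e_2-x_0e_1)^{\otimes3}-2\chi_b(x_0)e_1^{\otimes3}\pmod{\lambda_1,\lambda_2}.
\]
Let $w$ consist of three copies of the line of $e_2-x_0e_1$. Then $\varpi^{-1}u_0$ lies in $M_w\otimes\OO_\fp$, as does every integral vector orthogonal to $u_0$. Since $y\in G(\OO_\fp)\kappa(b)$, it follows that for some $w$ the lattice $\Lambda_y\cap M_w$ contains $\Lambda_y\cap W(\OO)$ with index at least $\N\fp$. If $y$ is balanced, the successive minima of $\Lambda_y\cap M_w$ therefore satisfy
\[
Z:=r_1r_2r_3r_4\ll X/P,\qquad 1/P\ll r_1\le r_4\ll X^{1/4+3\sigma}.
\]

We count triples $(\fp,w,\Lambda)$ with given dyadic minima. There are $O(P^4)$ pairs $(\fp,w)$. So if $r_1\gg1$, Lemma~\ref{flags} bounds the count by $O(P^4Z^5)=O(X^5/P)$. Otherwise, Lemmas~\ref{flags} and~\ref{short} bound it by a constant times
\[
P^{9/2+\eps}\,r_1^7\prod_{2\le i\le j}\max(1,r_ir_j).
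\]
The last product is one of the monomials
\[
1,\quad r_4^2,\quad r_3r_4^3,\quad r_3^3r_4^3,\quad r_2r_3r_4^4,\quad r_2r_3^3r_4^4,\quad r_2^2r_3^4r_4^4,\quad r_2^4r_3^4r_4^4.
\]
Since $r_1\le\min(1,r_2,r_3)$, their products with $r_1^7$ are respectively at most
\[
1,\quad Z^2,\quad Z^2r_4,\quad Z^3,\quad Z^3r_4,\quad Z^3r_4,\quad Z^4,\quad Z^4.
\]
So the count is $\ll P^{9/2+\eps}(1+X/P)^4X^{1/4+3\sigma}\ll X^{4.8+3\sigma}$ for $P\le X^{1.01}$. Including the unbalanced points, the number of $y$ is
\[
\ll X^{5-4\sigma+\eps}+X^{4\sigma+\eps}\bigl(X^{5-\eta}+X^{4.8+3\sigma}\bigr).
\]
Take $\sigma$ small in terms of $\eta$.\hfill$\Box$

\subsection{Primes dividing both invariants}

\begin{proposition}\label{add}
For every $\eta>0$ there exists $\delta>0$ with the following property. There are $O_\eta(X^{5-\delta})$ generic $y\in Y(\OO)$ with $\|y\|\le X$ such that $y\in\Omega_\fp$, $\fp\mid A$, and $\fp\mid B$ for some prime $\fp$ with $\N\fp>X^\eta$.
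\end{proposition}

\begin{proof}
For an isotropic $3$-plane $U$, the points $y$ with $\Lambda_y\supset U$ are the nonzero points of a plane $\Pi_U=\wedge^3U\otimes(U^\perp/U)$. On it, $A$ and $B$ are binary forms of degrees $2$ and $3$. Given $y$ and $\fp$ as in the statement, consider the following conditions on a hyperplane $U\subset\Lambda_y$:
\begin{itemize}
\item[(i)] the restriction of $B$ to $\Pi_U$ is nonzero modulo $\fp$;
\item[(ii)] the restrictions of $A$ and $B$ to $\Pi_U$ have nonzero resultant.
\end{itemize}
Condition (i) holds for some hyperplane modulo $\fp$. Indeed, we may take $y=\kappa(A,B)$ and $U=\langle\lambda_1,\lambda_2,\lambda_3\rangle$, and then $\Pi_U$ contains $\kappa(A,B')$ for every $B'$.

Condition (ii) holds for some hyperplane over $\bar F$. To see this, move $y$ to $y(a,S)$, where $S$ is diagonal in an orthonormal basis with distinct eigenvalues $\beta_i$. For a vector $n\neq0$, the points $y(a,S+c\,nn^T)$ lie in one plane $\Pi_U$, and $f_1$ sends them to
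\[
f_1(y)-acz\sum_in_i^2\prod_{j\ne i}(x-\beta_jz).
\]
As $n$ varies, we obtain every line through $f_1(y)$ in $\PP^4$. A general such line misses the surface $I=J=0$.

So each condition fails only for $U$ in a hypersurface of bounded degree, over $\OO/\fp$ or over $F$. Suppose that $y$ is balanced, and let $u_1,\dots,u_4$ attain the minima of $\Lambda_y\cap W(\OO)$. They form a basis at $\fp$ once $X$ is large. Choosing $(c_1,\dots,c_4)$ from a fixed, sufficiently large grid in $\OO^4$, we find a hyperplane $U=\{\sum x_iu_i:\sum c_ix_i=0\}$ that satisfies both conditions. By~\eqref{balanced}, it belongs to a flag of type $r_i=X^{1/4+O(\sigma)}$. By Lemma~\ref{flags}, the number of such $U$ is $\ll X^{(8+6+4)/4+O(\sigma)}=X^{9/2+O(\sigma)}$.

Fix $U$. The integral points of $\Pi_U$ form a lattice of rank two with covolume $\asymp H(U)^2=X^{3/2+O(\sigma)}$. By (ii), the resultant of $A$ and $B$ on this lattice is a nonzero ideal of norm $X^{O(1)}$. Since $y$ is primitive at $\fp$, this ideal is divisible by $\fp$, which leaves $O_\eta(1)$ choices for $\fp$. By (i), the point $y$ then lies in one of at most three sublattices of index $\N\fp$. In each of them, the vectors of length at most $X$ span $O(1+X^{1/2-\eta+O(\sigma)})$ lines. Hence the number of $y$ is
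\[
\ll X^{5-4\sigma+\eps}+X^{O(\sigma)}\bigl(X^{9/2}+X^{5-\eta}\bigr),
\]
and we again take $\sigma$ small.
\end{proof}

\subsection{Proof of the tail estimate}

\noindent{\bf Proof of Theorem~\ref{tailthm}:} We first remove the factor $\N\ft^3$. Given $\ft$, choose a nonzero $c\in\ft^{-1}$ with $\|c\|\ll1/\N\ft$. The map $b\mapsto(c^2A,c^3B)$ preserves $h$, and embeds the $b\in\II(X)$ with $\ft(b)=\ft$ in $\II(O(X/\N\ft))$. By~\eqref{total}, those $b$ with $\N\ft(b)>X^{\eta'}$ contribute $O(X^{5-\eta'+\eps})$ to our sum, for any $\eta'>0$. It therefore suffices to prove the theorem without the factor $\N\ft^3$.

We may assume that $\eta$ is small. If $\N\fs(b)>X^\eta$, then one of the following cases occurs.

\medskip\noindent\emph{Case 1: $\fm^2\mid\Delta$ for an ideal with $X^\eta<\N\fm\le X^{2\eta}$.} By Lemma~\ref{upper}(a) and~\eqref{density}, these $b$ contribute
\[
\ll\sum_\fm\bigl(X^{5+\eps}\N\fm^{-3/2}+\N\fm^CX^{5-\delta}\bigr).
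\]
Here $C$ and $\delta$ do not depend on $\eta$, so this saves a power of $X$ when $\eta$ is small.

\medskip\noindent\emph{Case 2: $\fp^2\mid\Delta$ for a prime with $\N\fp>X^\eta$, and either $\fp\mid A$ or $\N\fp\le X^{1.01}$.} The set $\BB$ of such $b$ has size $O(X^{5-\eta})$. Indeed, a nonzero $A$ has $O_\eta(1)$ prime divisors $\fp$ of this size, and for these $\fp\mid B$. When $\fp\nmid A$, the element $B$ lies in at most two classes modulo $\fp^2$. Apply Lemma~\ref{upper}(b) with $T$ a sufficiently small power of $X$. Propositions~\ref{mult} and~\ref{add}, applied to $c\mathcal Y$ with $O(T^4X)$ and $\eta/2$ in place of $X$ and $\eta$, give a power saving.

\medskip\noindent\emph{Case 3: $\fp^2\mid\Delta$ and $\fp\nmid A$ for a prime with $\N\fp>X^{1.01}$.} Let $K=F(\theta)$, where $\theta$ is a root of $\chi_b$. Since $\chi_b$ has a simple root modulo $\fp$, the discriminant of $K/F$ has valuation at most $1$ at $\fp$. So $\fp$ divides the index of $\OO[\theta]$, and $\N\disc(K/F)\ll X^6/\N\fp^2\le X^{3.98}$.

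As in Schmidt's bound for the number of fields~\cite{Sc}, consider the lattice of integers of $K$ with trace zero. It has rank two and covolume $\asymp\N\disc(K/F)^{1/2}$, so its first minimum $\mu$ satisfies $1\ll\mu\ll X^{0.995}$. A shortest vector generates $K$, and its minimal polynomial is $\chi_{b'}$ for some $b'\in\II(O(\mu))$, with $h(b')=h(b)$. By~\eqref{total}, the sum of $h^2$ over all fields with first minimum comparable to $\mu$ is $O(\mu^{5+\eps})$. Each such field contains $O(X^2/\mu^2)$ integers $\theta$ of trace zero and length $O(X)$, and $\theta$ determines $b$. Summing over dyadic $\mu$, we see that this case contributes $\ll\sum_\mu X^2\mu^{3+\eps}\ll X^{4.99}$.\hfill$\Box$

\section{The second moment of $|\Sel_2(E)|$}\label{final}

\subsection{Sieving to locally soluble orbits}

Let $\Phi$ be a weight with modulus $\fm$. Let $\Phi^*$ be obtained from $\Phi$ by restricting, at every prime $v\nmid\fm$, to the pairs $b$ with $H_v(b)=1$. Put $n_0(b)=1$ and $\tau_0=1$.

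\begin{theorem}\label{sieve}
If $\Phi$ is a weight of complexity at most $R$ and $m\in\{0,1,2\}$, then
\[
\sum_{b,\ \Delta\ne0}\Phi^*(t^{-1}b)\,n_m(b)=\tau_mX^5\int\Phi^*+O(R^CX^{5-\delta}).
\]
\end{theorem}

\begin{proof}
For $m=0$ this is a lattice point count followed by M\"obius inversion. Let $m\in\{1,2\}$, and put $Q=X^\eta$ for a small $\eta>0$. We may assume that $6\mid\fm$. Subtract from $\Phi_\infty$ a Lipschitz piece supported where $|\Delta|_v\ll1/Q$ for some $v\in\infty$, so that $|\Delta|_v\ge1/Q$ for all $v\in\infty$ on the support of what remains. By Lemma~\ref{upper}(a) and~\eqref{density}, this changes both sides by
\[
O\bigl(X^{5+\eps}Q^{-3/4}+(RQ)^CX^{5-\delta}\bigr).
\]
Lemma~\ref{test} now attaches a function $\phi_\infty$ to $\Phi_\infty$. For each prime $v$ and $k\ge0$, it also attaches a function $\phi_{v,k}$ to the restriction of $\Phi_v^*$ to $\{v(\fs)=k\}$. Put $\theta_{v,k}=\phi_{v,k}$ if $v\mid\fm$. If $v\nmid\fm$, put
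\[
\theta_{v,0}=\one_v,\qquad\theta_{v,k}=\phi_{v,k}-\one_v\cdot\one_{\{v(\fs)=k\}}\quad(k\ge1).
\]
For an integral ideal $\fn$, the function $\theta_\fn=\phi_\infty\prod_v\theta_{v,v(\fn)}$ has complexity at most $(RQ\,\N\fn)^C$. Let $y\in Y_b(F)$ be generic. By Lemma~\ref{integral}(b), the finite sum $\sum_\fn\Orb(\theta_\fn,y/t)$ equals $\Phi^*(t^{-1}b)$ if $y$ is everywhere locally soluble, and $0$ otherwise. So, apart from the negligible $b$ with $\chi_b$ reducible, the sum in the theorem is
\begin{equation}\label{expand}
\sum_\fn\ \sum_{y\in G(F)\backslash Y(F),\ y\ \mathrm{generic}}\Orb(\theta_\fn,y/t).
\end{equation}

A term of~\eqref{expand} vanishes unless $b\in\II(O(X))$, $\fn\mid\fs(b)$, and the classes of $y$ are unramified outside $\fm\Delta$. For each $b$ this leaves $O(X^\eps h(b)^2)$ terms, and each is $O(X^\eps\N\ft(b)^3)$ by Lemma~\ref{integral}. By Theorem~\ref{tailthm}, the terms with $\N\fn>Q$ therefore contribute $O(X^{5-\delta'})$ for some $\delta'=\delta'(\eta)>0$. By Theorem~\ref{orbitcount}, the other terms contribute
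\[
\tau_mX^5\sum_{\N\fn\le Q}\int\theta_\fn+O\bigl((RQ)^CX^{5-\delta}\bigr).
\]

It remains to complete the sum over $\fn$. Lemma~\ref{integral}(a) and~\eqref{density} give
\[
\sum_{k\ge1}q_v^{k/10}\int|\mu(\theta_{v,k},b)|\,db\ll\int_{b\in\OO_v^2,\ v(\Delta)\ge2}(1+v(\Delta))^3q_v^{3v(\ft)}|\Delta|_v^{-1/20}\,db\ll q_v^{-7/5}.
\]
For the last step, the part with $v(\ft)=0$ is $\ll\sum_{j\ge2}j^3q_v^{-7j/10}$, and the part with $v(\ft)=i\ge1$ is $O(i^3q_v^{(3-5+3/10)i})$ by rescaling. Thus $\sum_\fn\N\fn^{1/10}|\int\theta_\fn|\ll1$, and completing the sum costs $O(X^5Q^{-1/10})$. Finally, \eqref{mass} and~\eqref{localmass} give
\[
\sum_\fn\int\theta_\fn=\prod_v|2|_v^{-m}\cdot\int\Phi^*=\int\Phi^*.
\]
The theorem follows on taking $\eta$ small.
\end{proof}

\subsection{Proofs of the main theorems}

\noindent{\bf Proof of Theorem~\ref{main}:} Choose integral representatives $\fa$ for the ideal classes of $\OO$. Every elliptic curve has a model $b$ with $H_v(b)=|\fa|_v^{12}$ at all primes, for exactly one $\fa$, and this model is unique up to $\OO^\times$. These conditions at the primes are of the form $\prod_v\Phi^*_v$ for a fixed modulus.

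Write the height bound as $cX^6$, with $X=\|t\|$ and $c\asymp1$. Let $\mathcal D_\fa\subset F_\infty^2$ be the set on which $\prod_{v\in\infty}H_v(b)\le c\,\N\fa^{12}$. If $F$ is a number field, we also require that $(\log H_v(b))_{v\in\infty}$, taken modulo the direction of $\TT$, lie in a fixed fundamental parallelepiped for the action of the units. As in Schanuel's theorem, $\mathcal D_\fa$ is then bounded with Lipschitz parametrizable boundary. In the function field case it is compact and open.

Let $w_F$ be the number of roots of unity in $F$. A curve of height at most $cX^6$ has exactly $w_F/2$ models as above with $t^{-1}b\in\mathcal D_\fa$ if $AB\ne0$, and at most that many otherwise. Choose functions $\Phi_\infty^\pm$ with Lipschitz constant $O(X^\eta)$ such that
\[
0\le\Phi_\infty^-\le\one_{\mathcal D_\fa\smallsetminus\{AB=0\}}\le\one_{\mathcal D_\fa}\le\Phi_\infty^+\le1,\qquad\int(\Phi_\infty^+-\Phi_\infty^-)\ll X^{-\eta}.
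\]
Apply Theorem~\ref{sieve} to both, with $\eta$ small, and sum over $\fa$. We find that there are $\asymp X^5$ curves, and that the average of $n_m$ over them is $\tau_m+O(X^{-\delta})$. Since
\[
|\Sel_2|=n_1+1,\qquad|\Sel_2|^2=n_2+3n_1+1,
\]
the two moments are $2+1=3$ and $8+3\cdot2+1=15$, up to $O(X^{-\delta})$.\hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem~\ref{large}:} Fix a large $Q$, and impose the conditions of the family only at $\infty$ and at the primes of norm at most $Q$. As their boundaries have measure zero, we can approximate them from above and below by weights. The preceding proof then shows that the resulting family has a density, equal to the product of the local densities, and that $n_m$ has average $\tau_m$ on it.

A curve in this family that is not in the original one has $\fp^2\mid\Delta(b)$ for some prime with $\N\fp>Q$. Apply Theorem~\ref{sieve} and~\eqref{density} when $\N\fp\le X^\eta$, and Theorem~\ref{tailthm} when $\N\fp>X^\eta$. For small $\eta$, the sum of $|\Sel_2(E)|^2$ over these curves is
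\[
\ll\sum_{Q<\N\fp\le X^\eta}\bigl(X^5\N\fp^{-3/2}+\N\fp^CX^{5-\delta}\bigr)+o(X^5)\ll X^5Q^{-1/2}+o(X^5).
\]
By~\eqref{density}, the product of all the local densities is positive. The theorem follows on letting $X$, and then $Q$, tend to infinity.\hfill$\Box$

\begin{thebibliography}{99}\small
\bibitem{BH} M.~Bhargava and W.~Ho, Coregular spaces and genus one curves, \emph{Camb. J. Math.} 4 (2016), 1--119.
\bibitem{BS} M.~Bhargava and A.~Shankar, Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves, \emph{Ann. of Math.} 181 (2015), 191--242.
\bibitem{BSS} M.~Bhargava, A.~Shankar, and A.~Swaminathan, The second moment of the size of the $2$-Selmer group of elliptic curves, arXiv:2110.09063.
\bibitem{BSS2} M.~Bhargava, A.~Shankar, and A.~Swaminathan, The second moment of the size of the $2$-class group of monogenized cubic fields, arXiv:2506.05539.
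\bibitem{BSW} M.~Bhargava, A.~Shankar, and X.~Wang, Geometry-of-numbers methods over global fields II: Coregular representations, arXiv:2604.16978.
\bibitem{BV} E.~Bombieri and J.~Vaaler, On Siegel's lemma, \emph{Invent. Math.} 73 (1983), 11--32.
\bibitem{BHB} T.~Browning and R.~Heath-Brown, The geometric sieve for quadrics, arXiv:2003.09593.
\bibitem{Ek} T.~Ekedahl, An infinite version of the Chinese remainder theorem, \emph{Comment. Math. Univ. St. Paul.} 40 (1991), 53--59.
\bibitem{FLR} T.~Feng, A.~Landesman, and E.~Rains, The geometric distribution of Selmer groups of elliptic curves over function fields, arXiv:2003.07517.
\bibitem{FMT} J.~Franke, Yu.~Manin, and Yu.~Tschinkel, Rational points of bounded height on Fano varieties, \emph{Invent. Math.} 95 (1989), 421--435.
\bibitem{La} A.~Landesman, The geometric average size of Selmer groups over function fields, arXiv:1811.00966.
\bibitem{Po} B.~Poonen, Average rank of elliptic curves, S\'eminaire Bourbaki, arXiv:1203.0809.
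\bibitem{PR} B.~Poonen and E.~Rains, Random maximal isotropic subspaces and Selmer groups, \emph{J. Amer. Math. Soc.} 25 (2012), 245--269.
\bibitem{Sc} W.~M.~Schmidt, Number fields of given degree and bounded discriminant, \emph{Ast\'erisque} 228 (1995), 189--195.
\bibitem{ST} A.~Shankar and T.~Taniguchi, Secondary terms in the first moment of $|\Sel_2(E)|$, arXiv:2412.00995.
\bibitem{Th} J.~L.~Thunder, Siegel's lemma for function fields, \emph{Michigan Math. J.} 42 (1995), 147--162.
\bibitem{We} A.~Weil, \emph{Adeles and Algebraic Groups}, Progress in Mathematics 23, Birkh\"auser, 1982.
\end{thebibliography}

\end{document}
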